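\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ce}{\mathrm{Ce}}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\va}{\mathsf a}
\newcommand{\vc}{\mathsf c}
\newcommand{\vol}{\widehat{\mathrm{vol}}}
\newcommand{\pr}{\mathrm{pr}}

\title{The Ceresa cycle of a curve of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a complex curve of sufficiently large genus has torsion Ceresa cycle, or equivalently torsion Gross--Schoen cycle, if and only if it is hyperelliptic. The proof is arithmetic. It combines three inequalities for triple intersection numbers on a product of two curves over a number field with a localization theorem for the Bergman kernel, which holds on Riemann surfaces and on metrized graphs with constants independent of the genus.
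\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective curve of genus $g\ge2$ over a field of characteristic zero, and let $J$ be its Jacobian. After extending the field, choose a class $\xi$ of degree one with $(2g-2)\xi=\omega_X$, and embed $X$ in $J$ by $\iota(x)=x-\xi$. Two homologically trivial one-cycles are attached to $X$: the Ceresa cycle \cite{Cer}
\[\Ce(X)=\iota(X)-[-1]_*\iota(X)\in \mathrm{CH}_1(J)_\Q,\]
and the modified diagonal $\Delta_\xi\in\mathrm{CH}_1(X^3)_\Q$ of Gross and Schoen \cite{GS}. One vanishes exactly when the other does \cite[Theorem 1.5.5]{Zh10}. If $\xi$ is replaced by a class differing from it by a non-torsion point, the Ceresa cycle is never zero: intersect it with a symmetric theta divisor and sum in $J$.

For a hyperelliptic curve, $\xi$ can be taken to be a Weierstrass point, and $\Ce(X)=0$. For a very general curve of genus at least three, $\Ce(X)\neq0$ \cite{Cer}. Zhang asks in \cite[\S1.1]{Zh10} for which non-hyperelliptic curves the cycle is nonzero. Exceptions exist in small genus, among them infinitely many in genus three \cite{QZ,LS}.

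\medskip

The purpose of this paper is to answer the question in all but finitely many genera.

\subsection{The height of the Gross--Schoen cycle}
Suppose $X$ is defined over a number field. Let $f_1,f_2$ be the pull-backs of $\xi$ to $X\times X$, let $\Delta$ be the diagonal, and put $P=\Delta-f_1-f_2$. This class has a canonical adelic metric, and Zhang \cite{Zh10} proved
\begin{equation}\label{eq:zhang}
\langle\Delta_\xi,\Delta_\xi\rangle=\bar P^3=\frac{2g+1}{2g-2}\,w-\varphi .
\end{equation}
Here the left side is the Beilinson--Bloch height, $w>0$ is the self-intersection of the admissible dualizing sheaf, and $\varphi=\sum_v\varphi_v$ is a sum of local invariants. At a finite place, such triple products are computed on the square of the reduction graph, by means of the Gross--Schoen desingularization \cite{Zh10,Kolb,Ami}.

\subsection{Statement of the main results}

\subsubsection{Classification}
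\begin{thm}\label{thm:main}
There is an integer $g_0$ with the following property. A smooth projective complex curve $X$ of genus $g\ge g_0$ satisfies $\Ce(X)=0$ if and only if it is hyperelliptic.
\end{thm}

For instance, every smooth plane curve of large degree and every trigonal or bielliptic curve of large genus has a Ceresa cycle of infinite order. By specialization it is enough to consider curves over number fields. These fall into three classes, treated by the next three theorems.

\subsubsection{Curves with an ample class far from the fibres}
\begin{thm}\label{thm:ample}
There are absolute constants $c>0$ and $\epsilon\in\Q_{>0}$ such that the following holds. If $X$ is a curve of sufficiently large genus over a number field and $\epsilon g(f_1+f_2)-\Delta$ is ample, then $\langle\Delta_\xi,\Delta_\xi\rangle\ge c\,w>0$.
\end{thm}

\subsubsection{Correspondences with many fixed points}
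When this class is not ample, $X$ carries a correspondence of bounded degree with at least $\epsilon g$ fixed points. We use the correspondence itself to produce a nonzero height. For non-constant morphisms $p,q:Y\to X$ from a smooth projective curve, put
\begin{equation}\label{eq:lambda}
n=\deg(p,q)^*P,\qquad \lambda=-\frac{n}{2g\deg p},\qquad \lambda'=-\frac{n}{2g\deg q}.
\end{equation}

\begin{thm}\label{thm:corr}
Fix $D\geq 1$ and $\delta>0$. Let $X$ be a curve over a number field, of genus sufficiently large in terms of $D$ and $\delta$. If there are $p,q$ of degree at most $D$ with $|\lambda|,|\lambda'|\ge\delta$ and $\lambda\lambda'\le1-\delta$, then $\Ce(X)\ne0$.
\end{thm}

\subsubsection{Double covers}
The condition on $\lambda\lambda'$ fails for involutions that are close to being hyperelliptic.

\begin{thm}\label{thm:double}
There is $\theta_0>0$ such that $\Ce(X)\neq0$ for every curve $X$ over a number field which is a double cover of a curve of genus $g'$ with $1\le g'\le\theta_0g$.
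\end{thm}

\subsection{Earlier work}
Gao and Zhang \cite{GZ} proved a lower bound and the Northcott property for the height \eqref{eq:zhang} on a dense open subset of $\mathcal M_g$; see also \cite{Hain,KT} for the positive-dimensional part of the torsion locus. Non-vanishing is known for many Fermat and modular curves \cite{EM,KLQY,LR}, and for sets of density one in certain families \cite{SS}. These results do not bound the genus of the exceptions.

The use of the arithmetic Hodge index theorem on $X\times X$ to compare $w$ and $\varphi$ is due to de Jong \cite{dJ} and Wilms \cite{Wil}. It gives $w\ge\frac{g-1}{2g+1}\varphi$, which is half of what the positivity of \eqref{eq:zhang} requires. The classes $b(f_1+f_2)-\Delta$ are familiar from Vojta's proof of Mordell's conjecture. Correspondences have been used to detect $\Ce(X)$ through points of $J$ \cite{DRS,ELS}. Here those points may well be torsion, and we use local heights instead. Lower bounds for $\varphi_v$ were obtained by Cinkir \cite{Cin} for graphs and by Wilms \cite{Wil2} for Riemann surfaces. Our local estimates adapt classical arguments of Caccioppoli and Carleman.

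\subsection{Organization of the paper}
Section~\ref{sec:basic} collects the intersection theory we need. Section~\ref{sec:loc} proves the localization theorem, on which the rest depends. Theorems~\ref{thm:ample}, \ref{thm:corr} and \ref{thm:double} are proved in Sections~\ref{sec:ample}, \ref{sec:corr} and \ref{sec:double}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}.

\section{Basic definitions and properties}\label{sec:basic}

The number field is enlarged whenever necessary, so that all objects are defined over it and all curves have split strictly semistable reduction. Sums over $v$ run over the finite places and the complex embeddings. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute unless we say otherwise.

\subsection{Local data}
Let $X_v$ be the Riemann surface at $v$, or the reduction graph of the minimal regular model, with edges of length $\log N_v$ and vertex genera $g_u$. Functions on the graph are regarded as functions on the Berkovich curve through the retraction. We normalize $dd^c$ by $dd^c\log|\zeta|=\delta_0$ on surfaces and by $dd^cf=f''$, in the sense of distributions, on graphs. For a function $f$ with values in a Hilbert space and a measure $\beta$ of mass zero, set
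\[\D(f)=-\int f\cdot dd^cf,\qquad \E(\beta)=\sup_{f\text{ real}}\ \Bigl(\int f\,d\beta\Bigr)^2\Big/\D(f).\]
Let $\mu$ be the Arakelov, or admissible, probability measure \cite{Zh93}. Its Green function $G$ satisfies $dd^cG(x,\cdot)=\mu-\delta_x$ and $\int G(x,\cdot)\,d\mu=0$.

Let $\Pi$ be the orthogonal projection of square integrable $(1,0)$-forms onto holomorphic forms. On a graph, it is the projection of one-forms onto the cycle space. Off the diagonal, its kernel $B$ is $-\frac2\pi\partial_x\bar\partial_zG$ on a surface and $-\partial_x\partial_zG$ on a graph. Define a measure on $X_v\times X_v$ by
\[\m=|B(x,z)|^2\quad\text{on a surface},\qquad \m=B(x,z)^2+\sum_ug_u\delta_{(u,u)}\quad\text{on a graph}.\]
It is symmetric, with marginals $g\mu$, and $\varphi_v=2\int G\,d\m$ \cite[\S\S2.5, 3.5]{Zh10}.

\subsection{Adelic line bundles}
We use integrable adelic $\Q$-line bundles \cite{YZ}. For a function $F$ at a place $v$, the bundle $\bar L+F$ has its metric multiplied by $e^{-F}$, and $\langle F,\bar L,\bar L'\rangle=\int F\,c_1(\bar L)c_1(\bar L')$ is the local triple pairing. A real number stands for the pull-back of an arithmetic divisor of that degree.

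Let $\bar\omega$ and $\bar\Delta$ carry the admissible metrics. Put $\bar\xi=\bar\omega/(2g-2)$, $\bar f_i=\pr_i^*\bar\xi$ and $\eta=\bar\xi^2=w/(2g-2)^2$. The following facts can be found in \cite{Zh93,Zh10,dJ,Yuan}. One has
\begin{equation}\label{eq:numbers}
\bar f_i^3=0,\quad \bar f_1^2\bar f_2=\bar f_1\bar f_2^2=\bar\Delta\bar f_i\bar f_j=\eta,\quad \bar\Delta^2\bar f_i=-(2g-2)\eta,\quad \bar\Delta^3=w-\varphi .
\end{equation}
The bundle $\bar P=\bar\Delta-\bar f_1-\bar f_2+\eta$ is the pull-back of the canonically metrized Poincar\'e bundle. The N\'eron--Tate bundle is $\bar N=-\bar P|_\Delta=2g\bar\xi-\eta$. Both $\bar N$ and $\bar\xi$ are nef, and $\bar N^2=4g(g-1)\eta$. At every place,
\[c_1(\bar f_1)c_1(\bar f_2)=\mu\times\mu,\qquad c_1(\bar f_i)c_1(\bar P)=0,\qquad c_1(\bar P)^2=-2\m .\]
Finally, for $\bar M$ of degree zero on any curve, the Hodge index theorem gives
\begin{equation}\label{eq:hodge}
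-\bar M^2\ \ge\ \sum_v\E\bigl(c_1(\bar M)_v\bigr).
\end{equation}

\subsection{Curvature measures on $Y\times X$}
For a non-constant morphism $p:Y\to X$, put $\bar P_p=(p\times1)^*\bar P$. Given two such maps $p,q$, we write $x,y$ for the images of a point of $Y$, and $z$ for a point of the second factor. The Deligne pairing of $\bar P_p$ and $\bar P_q$ along $X$ is $(p,q)^*\bar P$. Let $\bar U$ be a linear combination of $\bar P_p$ and $\bar P_q$. Along either factor, $-\langle\bar U,\bar U\rangle$ is the pull-back of a N\'eron--Tate bundle, hence nef.

The measure $-\frac12c_1(\bar U)^2$ is nonnegative. On a surface it is the squared modulus of the corresponding combination of $B(x,z)$ and $B(y,z)$. At a finite place we use Gubler's formula for canonical measures \cite[\S6]{Gub}, on the Gross--Schoen model. The measure is carried by the product of the skeleta. On a product of two edges it is given by the same expression. Its remaining part consists of atoms at pairs of vertices. The mass of an atom is $-\frac12$ times the self-intersection, on a product of two curves, of a class of degree zero on both rulings, and this is nonnegative by Castelnuovo's inequality.

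Thus there are functions $\va,\vc$ with values in a Euclidean plane such that, relative to a reference measure which we omit from the notation,
\[-\tfrac12c_1(\bar P_p)^2=|\va|^2,\qquad -\tfrac12c_1(\bar P_p)c_1(\bar P_q)=\va\cdot\vc,\qquad -\tfrac12c_1(\bar P_q)^2=|\vc|^2 .\]
The image of $|\va|^2$ under $(x,z)$ is $(\deg p)\m$, and that of $|\vc|^2$ under $(y,z)$ is $(\deg q)\m$. On the support of these measures, the Green function of $(p\times1)^*\bar\Delta$ is $G(x,z)$. Writing $|_p$ for restriction to the graph of $p$, the induction formula \cite{CLT} gives, for two combinations $\bar U,\bar U'$,
\begin{equation}\label{eq:ind}
\bar U\bar U'\cdot(p\times1)^*\bar\Delta=\bar U|_p\cdot\bar U'|_p+\sum_v\int G(x,z)\,c_1(\bar U)c_1(\bar U').
\end{equation}

\subsection{Vanishing of triple products}
\begin{prop}\label{prop:van}
If $\Ce(X)=0$, then $\bar P_{p_1}\bar P_{p_2}\bar P_{p_3}=0$ for all non-constant $p_1,p_2,p_3:Y\to X$. In particular $\bar N^2=\frac{2g}{2g+1}\varphi$ and $w\le\varphi$.
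\end{prop}
\begin{proof}
Let $\bar{\mathcal P}_i$ be the pull-back of the Poincar\'e bundle to $Y\times J$ by $\iota p_i\times1$. For a one-cycle $Z$ on $J$, let $H(Z)$ be the height of $Y\times Z$ with respect to $\bar{\mathcal P}_1,\bar{\mathcal P}_2,\bar{\mathcal P}_3$. Then $H([-1]_*Z)=-H(Z)$, so it suffices to prove that $H$ respects rational equivalence.

If $Z=\mathrm{div}(f)$ on a surface $W\subset J$, then $H(Z)$ is a sum of integrals of $\log|f|$ against the measures $\prod_ic_1(\bar{\mathcal P}_i)$ on $Y\times W$ \cite{CLT}. Let $\bar N_J$ be the N\'eron--Tate bundle of $J$ and $\bar N_Y=\sum p_i^*\bar N$. For each integer $t\geq1$, the bundles $t^2\bar N_Y+\bar N_J\pm2t\bar{\mathcal P}_i$ are semipositive. Hence the total variation of our measures is at most $(t^2N_Y+N_J)^3/(2t)^3$, computed on $Y\times W$. This tends to zero because $N_Y^2=0$. The last assertion follows from \eqref{eq:zhang}.
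\end{proof}

\section{Localization of the Bergman kernel}\label{sec:loc}

Fix a place at which $X_v$ is not a point. On a graph, put $\nu_x=\delta_x$, $\gamma(x)=G(x,x)$ and $\ell=0$, and let $dA_x$ be the length element.

On a surface, let $r(x)$ be the minimum of $1$ and the hyperbolic injectivity radius. Let $\zeta_x$ be a coordinate centred at $x$ which maps the ball of radius $r(x)$ onto the unit disc, and let $\nu_x$ be the uniform probability measure on $|\zeta_x|=\frac14$. Put
\[\gamma(x)=1+\E(\nu_x-\mu),\qquad \ell(x,z)=\log^+\frac{r(x)}{\mathrm{dist}(x,z)} .\]
Let $dA_x\asymp r^{-2}dA_{\rm hyp}$ be the area element of $\zeta_x$ at $x$. The function $r$ varies by a bounded factor on a ball of radius one. Comparison with the Bergman kernel of the disc shows that $|B|$ and the density of $g\mu$ are bounded relative to $dA$.

In both cases, set
\[\gamma_0=\int\gamma\,d\mu,\qquad d_f(x,z)=\min\bigl(1,|f(x)-f(z)|\bigr).\]
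The next theorem says that $\m$ lives where the Green function is positive and comparable to its value near the diagonal.

\begin{thm}[Localization]\label{thm:loc}
For each $\delta>0$ there is $t>0$ such that, for $g$ large in terms of $\delta$,
\[\int_{G(x,z)<t\gamma(z)}\gamma(z)\,d\m\le\delta g\gamma_0 .\]
Moreover, there is an absolute $g_1$ such that $\varphi_v\asymp g\gamma_0$ for $g\ge g_1$.
\end{thm}

The proof uses three lemmas, valid for all $g\ge2$.

\subsection{The Green function}
\begin{lemma}\label{lem:green}
\begin{enumerate}
\item On a surface, $G(x,z)=\gamma(x)+\ell(x,z)+O(1)$ if $|\zeta_x(z)|\le\frac12$, and $G(x,z)\le\gamma(x)+O(1)$ otherwise. Also $1/r\lesssim\gamma$. On a graph, $G(x,z)\le\gamma(x)$.
\item We have $G\gtrsim-\gamma_0$ and $\|G\|_{L^2(\mu\times\mu)}\lesssim\gamma_0$.
\item There is a function $\rho$, smooth on a surface, with $\gamma\le\rho\lesssim\gamma$ and $dd^c\rho\ge-4g\mu$. In particular $\D(\rho)\lesssim g\gamma_0$.
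\item There is a Hilbert space valued function $f_0$ with $\D(f_0)\lesssim\sqrt g/\gamma_0$ such that, for all $x$ and all $z\in\operatorname{supp}\mu$, the negative part of $G$ satisfies
\[G^-(x,z)\lesssim\gamma_0\bigl(g^{-1/4}+d_{f_0}(x,z)^2\bigr).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For graphs this is the maximum principle. On a surface put $u=G(x,\cdot)$. The normalized flux of $u$ through the level $s$ is $\mu(u<s)\le1$. Hence the energy of $u$ on $\{s<u<s'\}$ is at most $s'-s$.

On a disc $|\zeta_y|<\frac34$, write $u=H+u_0$, where $u_0$ is the logarithmic potential of the restriction of $\mu-\delta_x$ and $H$ is harmonic. Let $L$ be the oscillation of $H$ on $|\zeta_y|\le\frac12$. Consider the circles of radius between $\frac12$ and $\frac34$ staying at distance $\frac1{20}$ from $x$. On each of them, $u$ takes all values of a fixed interval of length $L-O(1)$. The energy bound gives $L^2\lesssim L+1$. So
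\begin{equation}\label{eq:osc}
H\text{ has bounded oscillation on }|\zeta_y|\le\tfrac12\text{ and bounded gradient on }|\zeta_y|\le\tfrac14 .
\end{equation}
The first estimate follows. So does the second, as $u$ is subharmonic off $x$.

If $r(x)$ is small, the collar lemma provides a cylinder $\mathbb R/\mathbb Z\times(-L-1,L+1)$ with $L\asymp1/r(x)$, such that $\nu_x$ is supported at height at most $1$. By Fourier expansion, the part of height at most $L$ has $g\mu$-mass at most $1+2\sum_{j\geq1} e^{-4\pi j}<\frac32$. Testing $\nu_x-\mu$ against a tent function of energy $O(1/L)$ gives $\gamma(x)\gtrsim L$.

(2) Put $G_y=\int G(y',\cdot)\,d\nu_y(y')$. The function $G(x,\cdot)-G_y$ is superharmonic off the support of $\nu_y$. By the minimum principle and \eqref{eq:osc},
\[G(x,z)\ge G_y(x)+G_y(z)-\gamma(y)-O(1),\]
with no error term on a graph. Integration against $d\mu(y)$ gives the lower bound. By (1) and symmetry, $G(x,z)\lesssim\sqrt{\gamma(x)\gamma(z)}+\ell(x,z)$, whence the $L^2$ bound.

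(3) On a graph take $\rho=\gamma$, for which $dd^c\gamma=K-(2g-2)\mu$, with $K\ge0$ the canonical divisor \cite{Zh93}. On a surface let
\[\gamma_h(x)=\lim_{z\to x}\bigl(G(x,z)+\log\mathrm{dist}(x,z)\bigr).\]
This is the logarithmic ratio of the Arakelov and hyperbolic metrics, so $dd^c\gamma_h\ge-(2g-2)\mu$. By (1), $\gamma=\gamma_h+\log(1/r)+O(1)$ and $\log(1/r)\le\gamma/2+O(1)$. Take $\rho=2\gamma_h+$ constant.

(4) Let $\phi_k$ be the nonconstant orthonormal eigenfunctions for $\mu$, with eigenvalues $\lambda_k$, extended harmonically off $\operatorname{supp}\mu$. Put $\tau=g^{-1/4}\gamma_0$ and $\Xi=(e^{-\tau\lambda_k/2}\lambda_k^{-1/2}\phi_k)_k$. Positivity of the heat kernel gives
\[G(x,z)\ge-\tau+\Xi(x)\cdot\Xi(z)\ge-\tau-|\Xi(x)-\Xi(z)|^2 .\]
The first inequality extends to $x\notin\operatorname{supp}\mu$ by harmonicity. By (2), $\D(\Xi)=\sum e^{-\tau\lambda_k}\le\tau^{-2}\|G\|_{L^2}^2\lesssim\sqrt g$. Take $f_0=\Xi/\sqrt{\gamma_0}$ and use the lower bound in (2).
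\end{proof}

\subsection{Dipoles}
Let $V_x(z)$ be the derivative of $G(\cdot,z)$ at $x$, taken with respect to $\bar\zeta_x$ on a surface and along the edge on a graph. It is harmonic in $z\ne x$. The measure $\n=|\nabla V_x(z)|^2dA_xdA_z$ is symmetric, and $\m\le\n$ off the diagonal. Put
\[E_x(s)=\int_{G(x,\cdot)<s}|\nabla V_x|^2 .\]
On a surface, fix an absolute constant $c_0\le\frac14$ such that $G(x,\cdot)\ge\gamma(x)$ on $|\zeta_x|\le c_0$. Let $\chi_x$ be a fixed smooth function of $|\zeta_x|$, equal to $0$ on $|\zeta_x|\le c_0/2$ and to $1$ off $|\zeta_x|\le c_0$. On a graph let $\chi_x=1$.

\begin{lemma}\label{lem:dipole}
We have
\[\int E_x(\tfrac{\gamma(x)}2)\,dA_x\lesssim g,\qquad \int\gamma(x)E_x(\tfrac{\gamma(x)}2)\,dA_x\lesssim g\gamma_0,\qquad \int_{\chi_x(z)\neq0}|V_x(z)|^2dA_x\lesssim\gamma(z).\]
\end{lemma}
\begin{proof}
On a graph, the first two bounds follow from $\n\le\m$, and the last integral is $\D(G(\cdot,z))=\gamma(z)$.

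On a surface, $\chi_x(z)\ne0$ implies $G(x,z)\le\gamma(z)+O(1)$. Since $\D(\min(u,s))=\int(s-u)_+d\mu$ for $u=G(\cdot,z)$, the last bound follows from Lemma~\ref{lem:green}(1).

Now fix $x$, put $u=G(x,\cdot)$, and write $g\mu=k\,dA$. The function $V_x-(1-\chi_x)/2\bar\zeta_x$ is smooth, and its Laplacian is bounded and supported in the disc. Hence $E_x(\gamma(x))\lesssim1$. We have $\int|\partial V_x|^2=\frac{\pi^2}4k(x)$. By Stokes' formula, the planar isoperimetric inequality and Cauchy--Schwarz,
\[\Bigl|\int_{u<s}|\partial V_x|^2-|\bar\partial V_x|^2\Bigr|\le\frac1{4\pi}\Bigl(\int_{u=s}|\nabla V_x|\Bigr)^2\le\frac12E_x'(s).\]
As $|\nabla V|^2=2|\partial V|^2+2|\bar\partial V|^2$, this gives $E_x\le\pi^2k(x)+E_x'$. So $(E_x(s)-\pi^2k(x))e^{-s}$ is nondecreasing, and
\[E_x(\gamma(x)/2)\lesssim k(x)+e^{-\gamma(x)/2}.\]
It remains to note that $\gamma e^{-\gamma/2}dA\lesssim dA_{\rm hyp}$, because $1/r\lesssim\gamma$.
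\end{proof}

\begin{lemma}\label{lem:hankel}
For every Hilbert space valued function $f$ of finite energy,
\[\int d_f^2\,d\m+\int_{G<0}d_f^2\,d\n\ \lesssim\ \sqrt{g\gamma_0\D(f)} .\]
\end{lemma}
\begin{proof}
Let $M>0$ and $\chi=\min(1,(2-\rho/M\gamma_0)_+)$. By Lemma~\ref{lem:dipole} and symmetry, the region $\rho(z)>M\gamma_0$ contributes $O(g/M)$ to both integrals. Put $\phi(z)=d_f(x,z)\chi(z)\chi_x(z)$, which vanishes at $x$. Harmonicity of $V_x$ gives Caccioppoli's inequality
\[\int\phi^2|\nabla V_x|^2\le4\int|V_x|^2|\nabla\phi|^2 .\]
Integrate it over $x$. By Lemma~\ref{lem:dipole}, the terms in which $d_f$ or $\chi$ is differentiated are bounded by a constant times
\[\int\gamma\chi^2|\nabla f|^2+\int\gamma|\nabla\chi|^2\lesssim M\gamma_0\D(f)+g/M .\]
On a surface there remain the term in which $\chi_x$ is differentiated and the part of $\m$ with $|\zeta_x(z)|\le c_0$. By \eqref{eq:osc}, $V_x$ is bounded where $\nabla\chi_x\neq0$, and $B$ is bounded. So the Poincar\'e inequality on discs bounds both by $O(\D(f))$. This is $O(M\gamma_0\D(f))$ unless $\chi=0$, since $\rho\ge1$. Take $M^2=g/(\gamma_0\D(f))$.
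\end{proof}

Together with Lemma~\ref{lem:green}(4), this yields
\begin{equation}\label{eq:neg}
\int d_{f_0}^2\,d\m\lesssim g^{3/4},\qquad\int G^-d\m\le\int G^-d\n\lesssim g^{3/4}\gamma_0 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:loc}}
Fix $x$, not a vertex, and drop it from the notation. Let $u=G(x,\cdot)$ and $\psi(s)=\int_{u=s}|V|^2|\nabla u|$. For a regular value $s$ we have $E(s)=\mathrm{Re}\int_{u=s}\bar V\partial_nV$, so $E^2\le\psi E'$. For $0\le s\le\gamma/2$, Green's formula gives
\[\psi(s)\le2sE(\gamma/2)+\psi_0,\qquad\text{where}\quad \psi_0=2\int u^-|\nabla V|^2+2\pi\int_{u<\gamma/2}|V|^2d\mu .\]
Let $t<1/3$. If $\psi_0\le t\gamma E(\gamma/2)$, integrating $E'/E^2\ge1/\psi$ from $t\gamma$ to $\gamma/2$ gives $E(t\gamma)\le2E(\gamma/2)/\log(1/3t)$. Otherwise $\gamma E(t\gamma)\le\psi_0/t$. In both cases,
\[\gamma E(t\gamma)\le\frac{2\gamma E(\gamma/2)}{\log(1/3t)}+\frac{\psi_0}t .\]
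By \eqref{eq:neg} and Lemma~\ref{lem:dipole}, $\int\psi_0\,dA_x\lesssim g^{3/4}\gamma_0$. The atoms of $\m$ lie outside $\{G<t\gamma\}$. Therefore
\[\int_{G(x,z)<t\gamma(x)}\gamma(x)\,d\m\lesssim g\gamma_0\Bigl(\frac1{\log(1/3t)}+\frac{g^{-1/4}}t\Bigr),\]
and the first assertion follows by symmetry. Taking $\delta=\frac12$ and using \eqref{eq:neg}, we get $\varphi_v\ge tg\gamma_0-O(g^{3/4}\gamma_0)$. The upper bound for $\varphi_v$ follows from Lemma~\ref{lem:green}(1), since $\m\le g^2\mu\times\mu$ on a surface. \qed

\section{Proof of Theorem~\ref{thm:ample}}\label{sec:ample}

The theorem follows from a volume inequality and the construction of suitable test functions.

\begin{lemma}\label{lem:vol}
Let $\bar L$ be an integrable adelic line bundle on $X\times X$ with $L$ ample. Suppose $\bar L+\pr_1^*\bar M$ is semipositive at every place, for some nef $\bar M$ of positive degree on $X$. Then $\vol(\bar L)\ge\bar L^3$.
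\end{lemma}

\begin{lemma}\label{lem:test}
Let $g\ge g_1$. There is a family $\kappa=(\kappa_v)$ of functions on $X_v\times X_v$, zero at places of good reduction and of mean zero for $\mu\times\mu$, such that:
\begin{enumerate}
\item $\langle\kappa_v,\bar\Delta,\bar\Delta\rangle\le-\varphi_v/2$;
\item $\langle\kappa_v,\kappa_v,\bar\Delta\rangle$, $\langle\kappa_v,\kappa_v,\kappa_v\rangle$ and $g\langle\kappa_v,\kappa_v,\bar f_i\rangle$ are $O(\varphi_v)$;
\item for rational $b\ge4$ and $0<s\le1$, the bundle $b(\bar f_1+\bar f_2)-\bar\Delta-s\kappa$ becomes semipositive at every place after adding some $\pr_1^*\bar M$ as above.
\end{enumerate}
\end{lemma}

We use the following properties of arithmetic volumes on a surface \cite[\S5.2]{YZ}.
\begin{itemize}
\item For nef $\bar A,\bar A'$, one has $\vol(\bar A)=\bar A^3$ and $\vol(\bar A-\bar A')\ge\bar A^3-3\bar A^2\bar A'$.
\item If $\vol(\bar L)>0$, then on birational models $\bar L=\bar A+\bar E$, with $\bar A$ nef, $\bar E$ effective, and $\bar A^3$ arbitrarily close to $\vol(\bar L)$.
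\item $\vol^{1/3}$ is superadditive on nef bundles. With the previous item, this gives $\vol(\bar L)(\bar A^3)^2\le(\bar L\bar A^2)^3$ for $\bar A$ nef with $\bar A^3>0$ and $\bar L\bar A^2\ge0$.
\end{itemize}
Also, counting lattice points gives $\vol(\bar L+c)\le\vol(\bar L)+3cL^2$ for $c\ge0$ and $L$ ample.

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
Put $b=\epsilon g$, $\bar A=b(\bar f_1+\bar f_2)$, $\bar R=\bar\Delta+s\kappa$ and $\bar L=\bar A-\bar R$. By \eqref{eq:numbers}, $\bar A^3=6b^3\eta$ and $\bar A^2\bar R=4b^2\eta$. The two lemmas give
\[\bar L^3\le\vol(\bar L)\le\bar A^3\Bigl(1-\frac2{3b}\Bigr)^3\le\bar A^3-3\bar A^2\bar R+8b\eta .\]
Thus $\bar R^3\ge3\bar A\bar R^2-8b\eta$. Expanding with \eqref{eq:numbers} and Lemma~\ref{lem:test}, we find, for $\epsilon\le1$,
\[w-\varphi\ge\tfrac32s\varphi-Cs^2\varphi-C\epsilon w\]
with $C$ absolute. Fix a rational $s\le\min(1,1/2C)$. Then $(1+s)(w-\varphi)\ge(s-C\epsilon)w$. Choose $\epsilon<s/C$ and apply \eqref{eq:zhang}.
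\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Put $\bar F=\pr_1^*\bar M$. Since $L+F$ is ample, $\bar L+\bar F+c_1$ is nef for some constant $c_1$. Put $\bar L_t=\bar L+t\bar F+c$ for $0\le t\le1$, where $c$ is so large that $(c-c_1)\deg M\ge\bar M^2$ and $\bar L_t^3\ge1$ for all $t$. For $\bar E$ effective on a birational model, the projection formula gives
\[\bar E\bar L_t\bar F=\bar E(\bar L+\bar F+c_1)\bar F+\Bigl(c-c_1-(1-t)\frac{\bar M^2}{\deg M}\Bigr)E\cdot F\ge0 .\]
So if $\bar L_t=\bar A+\bar E$ with $\bar A$ nef, then $\bar A^2\bar F\le\bar A\bar L_t\bar F\le\bar L_t^2\bar F$. Whenever $\vol(\bar L_t)>0$, it follows that
\[\vol(\bar L_{t-\delta})\ge\vol(\bar L_t)-3\delta\bar L_t^2\bar F .\]
On the other hand $\bar L_{t-\delta}^3=\bar L_t^3-3\delta\bar L_t^2\bar F+3\delta^2\bar L\bar F^2$. Start from $\vol(\bar L_1)=\bar L_1^3$, descend to $t=0$ in steps of size $\delta$, and let $\delta\to0$. The volumes stay positive because $\bar L_t^3\geq1$. We obtain $\vol(\bar L+c)\ge\bar L^3+3cL^2$, hence the result.
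\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
By Theorem~\ref{thm:loc}, we may replace $O(\varphi_v)$ by $O(g\gamma_0)$.

\emph{Finite places.} Take $\kappa=G$, so that $\langle G,\bar\Delta,\bar\Delta\rangle=-\varphi_v$ and $\langle G,\bar\Delta,\bar f_i\rangle=0$. Let $\mathcal X$ be the minimal regular model. The closure $\Delta_0$ of the diagonal in the Gross--Schoen model of $\mathcal X\times\mathcal X$ is a Cartier divisor, isomorphic to $\mathcal X$, with normal bundle $\omega_{\mathcal X}^{-1}$. One has $\bar\Delta=\Delta_0+G$ \cite[\S3.5]{Zh10}, and this description is stable under ramified base change. So pairings of $\Delta_0$ with piecewise affine functions are computed by restriction to the diagonal. Passing to the uniform limit in one argument at a time, we get
\[\langle G,\Delta_0,\bar f_i\rangle=\gamma_0,\qquad\langle G,\Delta_0,\bar\Delta\rangle=-(2g-2)\gamma_0,\qquad\langle G,\Delta_0,G\rangle=-\D(\gamma).\]
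Since $G=\bar\Delta-\Delta_0$, part (2) follows.

For (3), our bundle equals $(b-1-s)(\bar f_1+\bar f_2)-(1+s)\bar P+s\Delta_0$ up to a constant, at every finite place. The bundle $g^2\bar f_1+\bar f_2-\bar P$ is semipositive, being up to a constant a positive multiple of the N\'eron--Tate height of $g\iota(x)+\iota(z)$. The bundle $\Delta_0+\pr_1^*\omega_{\mathcal X}$ is nef on the special fibre, as it is trivial on $\Delta_0$. So we can take for $\bar M$ the Arakelov dualizing sheaf plus a large multiple of $\bar\xi$.

\emph{Archimedean places.} Add an absolute constant to $\rho$ so that
\begin{equation}\label{eq:tail}
\int\bigl(G(x,z)-\rho(x)+1\bigr)_+\,g\,d\mu(z)\le\delta_1\quad\text{for all }x,
\end{equation}
where $\delta_1$ is a small absolute constant. This is possible by Lemma~\ref{lem:green}(1). Let $F$ be smooth and convex, with $F(t)=0$ for $t\le-1$ and $F(t)=t$ for $t\ge1$. For $j=1,2,3$ put
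\[F_j(t)=\int_{-\infty}^t(F')^j,\qquad\psi_j=F_j(\rho(x)-G),\qquad\kappa=\rho(x)-\psi_1 .\]
These functions are smooth on $X_v\times X_v$, and $0\le G-\kappa\le(G-\rho+1)_+$. Let $\Omega=c_1(\bar\Delta)$, so that $\Omega^2=2\mu\times\mu-2\m$. By \eqref{eq:tail}, $\int\kappa\,\Omega^2\le-\varphi_v+2\delta_1g$. This proves (1), as $\varphi_v\gtrsim g$. To give $\kappa$ mean zero we add a nonnegative constant, which preserves (1) and does not affect (2).

Let $\vartheta=\pr_1^*dd^c\rho$ and $\mu_i=\pr_i^*\mu$. Integration by parts gives, for every closed $(1,1)$-form $\Xi$,
\[\int\psi_1\,dd^c\psi_1\wedge\Xi=\int\psi_2\,(\vartheta-\Omega)\wedge\Xi,\qquad\int\psi_1(dd^c\psi_1)^2=\int\psi_3\,(\vartheta-\Omega)^2 .\]
Moreover $\vartheta^2=\vartheta\mu_1=0$ and $\vartheta\Omega=\vartheta\mu_2$. So each pairing in (2) is a linear combination of
\[\D(\rho),\qquad T_j=\int\psi_j\,\vartheta\mu_2,\qquad\int\psi_j\,\mu_1\mu_2,\qquad\int\psi_j\,\Omega^2 .\]
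As $0\le\psi_j\lesssim\rho+\gamma_0$, the last two are $O(\gamma_0)$ and $O(g\gamma_0)$. By \eqref{eq:tail}, $\int\psi_j\,d\mu(z)=\rho(x)+\text{constant}+O(1/g)$. Since $dd^c\rho$ has total variation at most $8g$, we get $T_j=-\D(\rho)+O(1)$. Hence all the pairings are $O(g\gamma_0)$. In addition,
\[\langle\kappa,\kappa,\bar f_1\rangle=-\int\psi_2\,\mu_1\mu_2,\qquad\langle\kappa,\kappa,\bar f_2\rangle=-\D(\rho)-2T_1+T_2-\int\psi_2\,\mu_1\mu_2\]
are both $O(\gamma_0)$. This proves (2).

Finally, convexity of $F$ gives $dd^c\kappa(x,\cdot)\le\mu$. So the curvature of our bundle is at least $(b-1-s)\mu>0$ on the fibres of $\pr_1$. It becomes positive after adding a large multiple of $\mu_1$, which proves (3).
\end{proof}

\section{Proof of Theorem~\ref{thm:corr}}\label{sec:corr}

In this section, implied constants may depend on $D$ and $\delta$, and $g$ is large. Note that $|\lambda|,|\lambda'|\le1/\delta$. Put
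\[\bar U=\bar P_q-\lambda\bar P_p,\qquad\bar U'=\bar P_p-\lambda'\bar P_q .\]
Their restrictions to the graphs of $p$ and $q$ are
\[\bar M=(p,q)^*\bar P+\lambda p^*\bar N,\qquad\bar M'=(p,q)^*\bar P+\lambda'q^*\bar N .\]
Both have degree zero by \eqref{eq:lambda}. The measures $\beta=-\frac12c_1(\bar M)$ and $\beta'=-\frac12c_1(\bar M')$ are the images on $Y$ of $\va\cdot\vc-\lambda|\va|^2$ and $\va\cdot\vc-\lambda'|\vc|^2$. Define
\[I_v=\int G(x,z)\,|\vc-\lambda\va|^2+G(y,z)\,|\va-\lambda'\vc|^2,\qquad Q_v=I_v+\E(\beta)+\E(\beta').\]

\begin{lemma}\label{lem:global}
If $\Ce(X)=0$, then $\sum_vQ_v\lesssim w/g$.
\end{lemma}
\begin{lemma}\label{lem:local}
At every place, $Q_v\gtrsim g\gamma_0$.
\end{lemma}

These lemmas imply the theorem. If $\Ce(X)=0$, they give $\varphi\lesssim w/g$ by Theorem~\ref{thm:loc}, whereas $0<w\le\varphi$ by Proposition~\ref{prop:van}.

\begin{proof}[Proof of Lemma~\ref{lem:global}]
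By Proposition~\ref{prop:van}, $\bar U^2\bar P_p=0$. Expand $\bar P_p$ and use \eqref{eq:ind}. Since $\eta U^2\le0$,
\[-\bar M^2+2\sum_v\int G(x,z)|\vc-\lambda\va|^2\le-\bar U^2\cdot(\pr_Y^*p^*\bar\xi+\pr_X^*\bar\xi).\]
The right side is a positive semidefinite quadratic form in $\bar U$, so it is bounded by a constant times the sum of its values at $\bar P_p$ and $\bar P_q$. These values are computed by Deligne pairings. Using $\bar\xi=(\bar N+\eta)/2g$, we find that they are $O((w+p^*\bar N\cdot q^*\bar N)/g)$. The same applies to $\bar U'$.

Put $\mathcal N=-\bar M^2-\bar M'^2$. We have $\bar M-\bar M'=\lambda p^*\bar N-\lambda'q^*\bar N$, and $-(\bar M-\bar M')^2\le2\mathcal N$ by \eqref{eq:hodge}. Hence $p^*\bar N\cdot q^*\bar N\lesssim w+\mathcal N$. Altogether,
\[\mathcal N+2\sum_vI_v\lesssim(w+\mathcal N)/g .\]
To conclude, absorb $\mathcal N/g$ and note that $\mathcal N\ge4\sum_v(\E(\beta)+\E(\beta'))$ by \eqref{eq:hodge}.
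\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
At a place of good reduction, $I_v=\gamma_0=0$. Otherwise write $I_v=I^+-I^-$, according to the positive and negative parts of $G$.

\begin{claim}
$I^+\gtrsim g\gamma_0$.
\end{claim}
Let $\Omega_1=\{G(x,z)\ge t\gamma(z)\}$ and $\Omega_2=\{G(y,z)\ge t\gamma(z)\}$. On $\Omega_1\cap\Omega_2$ we use the identity
\[(1-\lambda\lambda')\va=(\va-\lambda'\vc)+\lambda'(\vc-\lambda\va),\]
and on $\Omega_1\setminus\Omega_2$ the identity $\lambda\va=\vc-(\vc-\lambda\va)$. This gives, pointwise,
\[|\va|^2\lesssim1_{\Omega_1}|\vc-\lambda\va|^2+1_{\Omega_2}|\va-\lambda'\vc|^2+1_{\Omega_1^c}|\va|^2+1_{\Omega_2^c}|\vc|^2 .\]
Multiply by $\gamma(z)$ and integrate. The left side gives $g\gamma_0\deg p$, and the first two terms on the right give at most $I^+/t$. By Theorem~\ref{thm:loc}, the last two are as small a multiple of $g\gamma_0$ as we wish, for a suitable fixed $t$. The claim follows.

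\begin{claim}
$I^-\le\E(\beta)+\E(\beta')+O(g^{7/8}\gamma_0)$.
\end{claim}
Write $d=d_{f_0}$. By Lemma~\ref{lem:green}(4), \eqref{eq:neg} and the triangle inequality,
\[I^-\lesssim g^{3/4}\gamma_0+\gamma_0\int d(x,y)\,(|\va|^2+|\vc|^2).\]
The function $d(x,y)$ on $Y$ has energy $O(\sqrt g/\gamma_0)$. By the description of $\beta$,
\begin{align*}
|\lambda|\int d(x,y)|\va|^2&\le\int\bigl(d(x,z)+d(y,z)\bigr)|\va||\vc|+\Bigl|\int d(x,y)\,d\beta\Bigr|\\
&\lesssim g^{7/8}+\bigl(\sqrt g\,\E(\beta)/\gamma_0\bigr)^{1/2},
\end{align*}
where we used Cauchy--Schwarz and \eqref{eq:neg}. The same holds for $\vc$ and $\beta'$. The claim now follows from the arithmetic-geometric mean inequality, and the two claims prove the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:double}}\label{sec:double}

Let $\pi:X\to X'$ be the double cover, $\sigma$ its involution, and $\theta=g'/g$. We assume $\theta$ is small, so that $g\ge1/\theta$ is large. Primes denote the objects attached to $X'$, with the convention $\gamma_0'=0$ if $g'=1$. Put
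\[\bar P_+=\tfrac12(\bar P+\bar P_\sigma),\qquad\bar N_+=-\bar P_+|_\Delta,\qquad\mu_+=\tfrac12\pi^*\mu',\]
so that $c_1(\bar N_+)=2g'\mu_+$. At each place, define
\[\m_+=-\tfrac12c_1(\bar P_+)c_1(\bar P),\qquad\Theta_v=\int G\,d\m_+,\qquad\E_v=\E(\mu_+-\mu),\qquad S_v=\gamma_0+g\E_v .\]
Since $S_v\ge1$ at archimedean places, the theorem follows from the next two lemmas.

\begin{lemma}\label{lem:dglobal}
If $\Ce(X)=0$, then $\sum_v\Theta_v\gtrsim g'\sum_v(S_v+\gamma_0'/\theta)$.
\end{lemma}
\begin{lemma}\label{lem:dlocal}
Given $\delta>0$, if $\theta$ is small enough, then $\Theta_v\le\delta g'(S_v+\gamma_0'/\theta)$ at every place.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:dglobal}}
Expanding the last factor in $\bar P_+\bar P\bar P=0$ and using \eqref{eq:ind}, we get
\[2\sum_v\Theta_v=\bar N_+\bar N+2\bar N_+\bar\xi-2g'\eta=\Bigl(1+\frac1g\Bigr)\bar N_+\bar N-\frac\theta{2g}\bar N^2 .\]
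By \eqref{eq:hodge} applied to $\bar N_+-\theta\bar N$,
\[2\theta\,\bar N_+\bar N\ge\bar N_+^2+\theta^2\bar N^2+4g'^2\sum_v\E_v .\]
Since $\bar N_+$ is nef, it follows that
\[4\sum_v\Theta_v\ge\bar N_+^2/\theta+\theta\bar N^2+4gg'\sum_v\E_v .\]
By Proposition~\ref{prop:van} and Theorem~\ref{thm:loc}, $\bar N^2\gtrsim g\sum\gamma_0$. This finishes the case $g'=1$.

For $g'\ge2$, pushing forward shows that the Ceresa cycle of $X'$ based at $\pi_*\xi$ vanishes. Thus $\pi_*\xi=\xi'$ up to torsion, $\bar N_+=\frac12\pi^*\bar N'$, and $\bar N_+^2\gtrsim\varphi'$ by Proposition~\ref{prop:van}. It remains to see that $\varphi_v'\gtrsim g'\gamma_0'$. This is Theorem~\ref{thm:loc} if $g'\ge g_1$. For the finitely many smaller genera, we use known results.

On a graph of total length $L'$, Zhang's formula \cite[Theorem 1.3.1]{Zh10} reads
\[\varphi_v'=(2g'+1)\gamma_0'+\tfrac14\D(\gamma')-\tfrac14L',\]
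and $L'\le39\varphi_v'$ by Cinkir's theorem \cite{Cin}. A surface of fixed genus is covered by $O(1/\mathrm{sys})$ discs as in \eqref{eq:osc}, so $\gamma_0'\lesssim1/\mathrm{sys}$. On the other hand $\varphi_v'\gtrsim1/\mathrm{sys}$. Indeed, $\varphi$ is positive and continuous on $\mathcal M_{g'}(\mathbb C)$, and near the boundary it dominates a positive multiple of a Green function of the boundary divisor \cite[\S\S1.4, 3]{Yuan}. Such a Green function is comparable to $1/\mathrm{sys}$. \qed

\subsection{Proof of Lemma~\ref{lem:dlocal}}
We drop the index $v$, and assume $X_v$ is not a point. We begin with three estimates. First, by Lemma~\ref{lem:green}(3),
\begin{equation}\label{eq:d1}
\int\gamma\,d\mu_+\le\int\rho\,d\mu+\sqrt{\D(\rho)\E}\lesssim S .
\end{equation}
Second, for every Hilbert space valued $f$,
\begin{equation}\label{eq:d2}
\int d_f(x,\sigma x)^2d\mu_+\lesssim\theta+\sqrt{\D(f)S/g}.
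\end{equation}
To see this, take $p=\mathrm{id}$ and $q=\sigma$. The measure $|\va+\vc|^2$ has mass $4g'$, and
\[d_f(x,\sigma x)|\va|\le d_f(x,z)|\va|+d_f(\sigma x,z)|\vc|+|\va+\vc| .\]
By Lemma~\ref{lem:hankel} we get \eqref{eq:d2} with $\mu$ in place of $\mu_+$. Changing the measure costs $O(\sqrt{\D(f)\E})$.

Third, let $\alpha$ run over an orthonormal basis of the $\sigma$-invariant forms in the image of $\Pi$. For a real function $F$,
\begin{equation}\label{eq:d3}
\int F(x)F(z)\,d\m_+=\sum_\alpha\|\Pi(F\alpha)\|^2+g'\sum_{u}F(u)^2\mu_+(\{u\})\le g'\int F^2d\mu_+ ,
\end{equation}
where the sum over vertices $u$ is absent on a surface.

\subsubsection{The case $g'\ge2$}
We first show that $\Theta\lesssim g'\int\gamma\,d\mu_+$. The kernel $\mathsf K(x,z)=\iint G\,d\nu_xd\nu_z$ is positive semidefinite, and $\mathsf K(x,x)\le\gamma(x)$. So \eqref{eq:d3} gives this bound for $\int\mathsf K\,d\m_+$. On a graph, $\mathsf K=G$. On a surface, Jensen's formula gives
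\[G-\mathsf K=H(x,z)-c(x)-c(z),\]
with $c\ge0$, $0\le H\lesssim1+\ell$, and $H=0$ unless $\mathrm{dist}(x,z)\lesssim r(x)$. The marginals of $\m_+$ are $g'\mu_+=k_+dA$, so the terms in $c$ contribute negatively. Since $|\m_+|\lesssim(k_+(x)+k_+(z))dA_xdA_z$, the term $H$ contributes $O(g')$. This proves the bound.

Let $h(x)=\int G(x,\cdot)\,d\mu_+$, so that $\int h\,d\mu_+=\E$. Comparing Laplacians and means, we find
\[G'(\pi x,\pi z)=G(x,z)+G(x,\sigma z)-2h(x)-2h(z)+2\E .\]
Let $z\to x$ and integrate against $\mu_+$. On a surface this gives
\[\int\gamma_h\,d\mu_+=\int\gamma_h'\,d\mu'+\int\log\frac1{|d\pi|}\,d\mu_+-\int G(x,\sigma x)\,d\mu_++2\E,\]
where $|d\pi|$ is measured in the hyperbolic metrics. On a graph the same holds with $\gamma,\gamma'$ in place of $\gamma_h,\gamma_h'$ and without the logarithmic term.

Write $g'\mu'=k'dA'_{\rm hyp}$, so that $k'\lesssim r'^{-2}\lesssim\gamma'^2$. Then $|d\pi|^{-2}=(k'/2g')\,dA_{\rm hyp}/d\mu_+$. By Jensen's inequality, the logarithmic term is $O(\log(1/\theta)+\gamma_0')$. By Lemma~\ref{lem:green}(4) and \eqref{eq:d2}, $\int G^-(x,\sigma x)\,d\mu_+\lesssim\theta^{1/4}S$. On a surface, $\gamma\le2\gamma_h+O(1)$ and $\gamma_0'\ge1$. In both cases we conclude that
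\[\Theta\lesssim g'\bigl(\gamma_0'\log(1/\theta)+\theta^{1/4}S\bigr),\]
which proves the lemma for $g'\geq2$.

\subsubsection{The case $g'=1$}
We have to show that $\Theta=o(S)$ as $g\to\infty$, uniformly. On a graph, put $a=0$ and let $L$ be the length of the reduction graph of $X'$, a circle or a point. On a surface, put $a=1$ and let $L$ be the imaginary part of the reduced period of $X'$.

\begin{claim}\label{claim:S}
$L+a\log g\lesssim S$.
\end{claim}
Testing against functions on $X'$ gives $\gamma(x)+\E\gtrsim\E(\pi_*\nu_x-\mu')$ for every $x$. On a graph the right side is at least $L/12$.

On a surface, give $X'$ the flat metric of area one. The support of $\pi_*\nu_x$ has diameter $O(m^{1/2})$, where $m=\mu_+(|\zeta_x|\le\frac12)$. Testing $\mu_+-\mu$ against a bump function shows that $m\lesssim\sqrt\E+1/g$. For points at bounded flat distance $d$, the Green function of $X'$ is at least $cL+\log(1/d)-O(1)$, with $c>0$ absolute. Hence $\gamma_0+\E\gtrsim L+\log(1/m)$. Either $\E\le g^{-1/2}$, and $\log(1/m)\gtrsim\log g$, or else $S\ge\sqrt g$. The claim follows.

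\medskip

Expand $G$ in a $\D$-orthonormal basis of even and odd functions of $\mu$-mean zero, and apply \eqref{eq:d3}. Since there is only one invariant form, or one orbit of vertices charged by $\mu_+$, the even functions contribute exactly $\E$. For the odd ones, use the odd eigenfunctions $\phi_k$ for the measure $\mu_+$. These are orthonormal in $L^2(\mu_+)$, and we write $\D(\phi_k)=1/\vartheta_k$ with $\vartheta_1\ge\vartheta_2\ge\cdots$. We obtain
\[\Theta=\E+\sum_k\vartheta_kb_k,\qquad0\le b_k\le1 .\]
On a surface, $b_k=\|\Pi(\phi_k\alpha)\|^2$, so $\sum b_k\le g$ by Bessel's inequality. By Lemma~\ref{lem:green} and \eqref{eq:d1}, $\vartheta_1\le\|G\|_{L^2(\mu_+\times\mu_+)}\lesssim S$.

The heat kernel of $\mu_+$ is positive, so its odd part is dominated by its even part, which is the heat kernel of $X'$. On $\operatorname{supp}\mu_+$ this gives
\begin{equation}\label{eq:weyl}
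\sum_{\vartheta_k\ge s}\phi_k(x)^2\lesssim1+\sqrt{L/s}+a/s\qquad(s>0).
\end{equation}
The number of $k$ with $\vartheta_k\ge s$ satisfies the same bound. We cut the sum at $s_0=S/g$. Integrating this bound over $0<s<s_0$, and using $\sum b_k\le g$ on a surface, we get
\[\sum_{\vartheta_k<s_0}\vartheta_kb_k\lesssim s_0+\sqrt{Ls_0}+a\log(2+S)=o(S),\]
by Claim~\ref{claim:S}. By the same claim, the number $n_0$ of remaining indices is $O(g/\log g)$. Let
\[f=\bigl(\sqrt{\vartheta_k/S}\,\phi_k\bigr)_{k\le n_0},\]
so that $\D(f)=n_0/S$. Integrating \eqref{eq:weyl} up to $s=\vartheta_1$ shows that, on $\operatorname{supp}\mu_+$,
\[S|f|^2\lesssim\vartheta_1+\sqrt{L\vartheta_1}+a\log g\lesssim S .\]
As $f$ is odd, it follows that $|f(x)|^2\lesssim d_f(x,\sigma x)^2$. Now \eqref{eq:d2} gives
\[\sum_{k\le n_0}\vartheta_k=S\int|f|^2d\mu_+\lesssim S\bigl(1/g+\sqrt{n_0/g}\bigr)=o(S).\]
Since $\E\le S/g$, the lemma is proved. \qed

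\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The cycle of a hyperelliptic curve vanishes, as recalled in the introduction. Let $X$ be a non-hyperelliptic curve of large genus with $\Ce(X)=0$. Spread out $X$, $\xi$ and the rational equivalence over a variety defined over $\overline\Q$. The non-hyperelliptic locus is open, so by specialization we may assume that $X$ is defined over a number field.

Put $b=\epsilon g$. By Proposition~\ref{prop:van} and Theorem~\ref{thm:ample}, the class $b(f_1+f_2)-\Delta$ is not ample. Its square is positive, and it has positive degree on $\Delta$ and on the fibres. By the Nakai--Moishezon criterion, there is an irreducible curve $\Gamma\ne\Delta$, of degrees $d_1,d_2\ge1$ over the two factors, with
\[n=\Gamma\cdot P\ge(b-1)(d_1+d_2).\]
Adjunction and the Hurwitz formula give $\Gamma^2\ge-(2g-2)\min(d_1,d_2)$. As $P^2=-2g$, the Hodge index theorem gives
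\begin{equation}\label{eq:cast}
n^2\le2g(2d_1d_2-\Gamma^2)\le4gd_1d_2+4g^2\min(d_1,d_2).
\end{equation}
Comparing the two bounds on $n$, we get $d_1+d_2\le3/\epsilon^2$ for large $g$.

Let $Y$ be the normalization of $\Gamma$, with its projections $p,q$. Then $|\lambda|,|\lambda'|\ge\epsilon/4$. We may assume $\theta_0\le\frac14$. There are three cases.
\begin{itemize}
\item If $\max(d_1,d_2)\ge2$, then $\lambda\lambda'\le\frac1g+\frac12\le\frac34$ by \eqref{eq:cast}.
\item If $\Gamma$ is the graph of an automorphism of order at least three, it has at most $g+2$ fixed points by the Hurwitz formula. So $n\le g$ and $\lambda\lambda'\le\frac14$.
\item If $\Gamma$ is the graph of an involution with quotient of genus $g'$, then $n=2g-4g'$. We have $g'\ge1$ as $X$ is not hyperelliptic, so $g'>\theta_0g$ by Theorem~\ref{thm:double}. Hence $\lambda\lambda'=(1-2g'/g)^2\le1-\theta_0$.
\end{itemize}
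In each case Theorem~\ref{thm:corr} applies, with $D=3/\epsilon^2$ and $\delta=\min(\epsilon/4,\theta_0)$. It gives $\Ce(X)\ne0$, a contradiction. \qed

\begin{remark}\rm
We have not computed $g_0$, and the argument would give a very large value. The theorem concerns rational equivalence, and says nothing about the Abel--Jacobi image or algebraic equivalence. For the curves of Theorems~\ref{thm:corr} and \ref{thm:double} we prove non-vanishing of the cycle, but not that $\langle\Delta_\xi,\Delta_\xi\rangle\ge0$. The latter is predicted for all curves by the arithmetic standard conjecture of Gillet and Soul\'e \cite[Conjecture 1.4.1]{Zh10}, and remains open.
\end{remark}

\end{document}
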